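# Tropical contractions and the collapse of Calabi–Yau complete intersections to spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Gross–Wilson and Kontsevich–Soibelman collapse conjecture for the standard maximal degenerations of Calabi–Yau complete intersections in projective space, in every dimension. This includes the Dwork family of quintic threefolds. The Ricci-flat metrics converge in the Gromov–Hausdorff sense to a topological $n$-sphere. The limit metric is a smooth real Monge–Ampère metric outside a set of finite $(n-2)$-dimensional Hausdorff measure. The Gromov–Hausdorff approximations are explicit: they are complex analogues of Yamamoto's non-archimedean SYZ fibration.

## 1. Introduction

Consider a maximally degenerate polarized family of Calabi–Yau $n$-folds, with Ricci-flat metrics scaled to have diameter one. Gross–Wilson [GW] and Kontsevich–Soibelman [KS1, KS2] conjectured that the family has a Gromov–Hausdorff limit with three properties:

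- A dense open subset is an integral affine manifold, on which the metric is locally $D^2u$ with $\det D^2u$ constant.
- The complement of this subset has Hausdorff dimension at most $n-2$.
- The limit is homeomorphic to the essential skeleton. It is a sphere if the fibres are simply connected with holonomy $SU(n)$.

### 1.1. The result

Let $n\ge2$. Let $I=I_1\sqcup\dots\sqcup I_r$ be a set with $n+r+1$ elements, where $k_a:=|I_a|\ge2$. Fix positive integers $\lambda_a$ and homogeneous polynomials $F_a$ of degree $k_a$. Put

$$X_t=\Big\{z\in\mathbb P(\mathbb C^I):\ \prod_{j\in I_a}z_j=t^{\lambda_a}F_a(z)\ \text{ for } 1\le a\le r\Big\}.$$

We make one assumption.

$(*)$ At each $q\in X_0$, the $F_a$ that vanish at $q$ have linearly independent differentials along the torus orbit of $q$.

In particular, no $F_a$ vanishes at a coordinate point. By Bertini's theorem, $(*)$ holds for general $F_a$. It also holds for the Fermat polynomial when $r=1$. After rescaling $t$, we assume that $|F_a|\le1$ on the closed unit polydisc.

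For small $t\ne0$, $X_t$ is a Calabi–Yau manifold of dimension $n$. Put $L=\log(1/|t|)$. Let $\omega_t\in\frac{2\pi}{L}c_1(\mathcal O(1))$ be the Ricci-flat Kähler form. Write $g_t$, $d_t$ and $\mu_t$ for its metric, distance and normalized volume measure.

The limit space is

$$B=\Big\{b\in\mathbb R^I:\ \max_j b_j=0,\quad \sum_{j\in I_a}b_j=-\lambda_a\ \text{ for all }a\Big\}.$$

This is the boundary of a product of simplices, so it is an $n$-sphere. Let $\mathrm{vol}$ be the lattice measure on its facets, and put $\mu=\mathrm{vol}/\mathrm{vol}(B)$.

Let $\Gamma\subset B$ be the set of $b$ that have at least two zero coordinates and for which, in some block $I_a$, the smallest coordinate occurs at least twice. Put $M=B\setminus\Gamma$. It carries the integral affine structure of the Gross–Siebert program, recalled in §2.

For $z\in X_t$ put $x_j(z)=L^{-1}\log\big(|z_j|/\max_k|z_k|\big)$. Then $x(z)$ lies in the compact set

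$$\Theta=\Big\{x\in[-\infty,0]^I:\ \max_jx_j=0,\quad \sum_{j\in I_a}x_j\le-\lambda_a\ \text{ for all }a\Big\}.$$

Define the *tropical contraction* $\delta:\Theta\to B$ by

$$\delta(x)_j=\max(x_j,c_a)\qquad(j\in I_a),$$

where $c_a\in[-\infty,0)$ is chosen so that the sum over $I_a$ equals $-\lambda_a$. Such a $c_a$ exists by continuity, and the resulting vector is unique by monotonicity. The graph of $\delta$ is closed, so $\delta$ is continuous. Put $\delta_t=\delta\circ x:X_t\to B$.

**Theorem.** *There is a smooth Riemannian metric $g$ on $M$ with the following properties.*

1. *In integral affine charts $g=D^2u$, where $\det D^2u$ is a positive constant.*
2. *The Riemannian distance of $g$ extends to a distance $d$ on $B$. For some $C,\beta>0$,*
$$C^{-1}|b-b'|^{\beta}\le d(b,b')\le C|b-b'|^{1/2}.$$
*Thus $(B,d)$ is the completion of $(M,g)$, and it is homeomorphic to $S^n$.*
3. *The set $\Gamma$ has finite $(n-2)$-dimensional Hausdorff measure in $(B,d)$.*
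4. *As $t\to0$, we have $(\delta_t)_*\mu_t\to\mu$ weakly, and*
$$\sup_{z,z'\in X_t}\big|d_t(z,z')-d(\delta_tz,\delta_tz')\big|\longrightarrow0.$$
*Hence $(X_t,d_t,\mu_t)\to(B,d,\mu)$ in the measured Gromov–Hausdorff sense, without passing to a subsequence.*
5. *Over compact subsets of $M$, the maps $\delta_t$ are uniformly approximated by smooth torus fibrations. On local universal covers, $g_t$ converges smoothly to the semi-flat metric $\sum u_{jk}(dy_jdy_k+d\theta_jd\theta_k)$.*

For $\lambda_a=1$ and general $F_a$, the space $-B$ is the dual intersection complex of Gross's toric degeneration [Gr], with its barycentric discriminant. Yamamoto [Ya, Theorem 1.1] identifies it with the essential skeleton, and shows that its affine structure is induced by an affinoid torus fibration. So the Gromov–Hausdorff limit *is* the essential skeleton, and the metric and non-archimedean affine structures agree. This is the prediction of [KS2, Conjecture 3].

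### 1.2. Previous results and what is new

Forms of the conjecture are known for K3 surfaces [GW, GTZ, OO], for abelian varieties and their finite quotients [Od, GO], and for certain hyperkähler limits [TZ]. To my knowledge, it was not known for any family with holonomy $SU(n)$ and $n\ge3$.

For hypersurfaces ($r=1$), the best results were the following.

- Y. Li [Li1] showed, for the Fermat family, that subsequential limits contain a dense open set locally isometric to a Monge–Ampère manifold. The arXiv version also states subsequential convergence to the completion of that manifold (Theorem 5.10), and leaves the topology of the completion open (Remark 5.9). We do not use these results.
- Hultgren, Jonsson, Mazzon and McCleerey [HJMM] solved the real Monge–Ampère equation on $B$; see also Pille-Schneider [PS]. They formulated the precise conjecture that the completion is homeomorphic to $B$ and equals the Gromov–Hausdorff limit.
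- Andreasson and Hultgren [AH] proved that the solution is smooth on $M$.
- These five authors [AHJMM, Theorem C] constructed a Hölder surjection from $B$ onto the completion. They proved that it is injective for $n\le2$, and left $n\ge3$ open.

For complete intersections, Goto and Yamamoto [GY] reduced the weak metric SYZ conjecture to solving a real Monge–Ampère equation. The weak metric SYZ conjecture has since been proved in general by Blum–Liu [BL] and Li [Li3]. It concerns subsets of almost full volume, and does not determine the Gromov–Hausdorff limit.

Parts (2)–(4) of the Theorem are new for $n\ge3$, already for the quintic. For $r\ge2$ we also construct the smooth solution in part (1). We do not treat arbitrary maximal degenerations, because §2 uses the symmetry of $B$. The $F_a$ themselves need not be symmetric.

### 1.3. Method

The key idea of [Ya] is to give each vertex of $B$ its own torus chart, valid over its whole open star, and to assemble these charts by one tropical contraction. We carry this out on the complex fibres in §3. The contraction then turns the real solution $\Phi$ into a global plurisubharmonic potential $\Phi\circ\delta_t$. In §4 we show that this potential uniformly approximates the Calabi–Yau potential, following Li's strategy [Li1]. The charts over whole stars are what control the potential above $\Gamma$.

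The main difficulty is to show that the metric does not contract parts of $\Gamma$. In §5 we show that almost all geodesics avoid $\Gamma$, which gives a Euclidean upper bound on volume growth. In §6 a monotonicity formula shows that each point of $B$ contributes a definite amount to this volume. A very short curve with distant endpoints would contribute too much.

Throughout, $c$ and $C$ denote positive constants independent of $t$.

## 2. The Monge–Ampère metric

### 2.1. Charts

The facets of $B$ are $B_m=\{b_m=0\}$, with interiors $B_m^\circ$. A vertex $v$ is given by a choice of $v_a\in I_a$ for each $a$. Its coordinates are $-\lambda_a$ at $v_a$ and zero elsewhere. Put $J_v=I\setminus\{v_1,\dots,v_r\}$, and let

$$\pi_v:\mathbb R^I\to N_v:=\mathbb R^{J_v}/\mathbb R(1,\dots,1)\cong\mathbb R^n$$

be the projection. Define subsets $U_v\subset P_v\subset S_v$ of $B$ by the following conditions, imposed for all $a$ and all $j\in I_a\setminus\{v_a\}$:

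$$U_v:\ b_{v_a}<b_j,\qquad P_v:\ b_{v_a}\le b_j,\qquad S_v:\ b_{v_a}<0.$$

The set $S_v$ is the open star of $v$. The $P_v$ cover $B$. The $U_v$ are disjoint, and their union has full measure.

The map $\pi_v$ is bi-Lipschitz on $S_v$, with inverse

$$b_j=y_j-\max y\quad(j\in J_v),\qquad b_{v_a}=-\lambda_a+\sum_{k\in I_a\setminus\{v_a\}}(\max y-y_k).\tag{2.1}$$

By (2.1), $b_{v_a}$ and $b_{v_a}-b_j$ are convex functions of $y$. Hence $\pi_vS_v$ is convex, and $\pi_vP_v$ is a convex polytope with interior $\pi_vU_v$.

The open sets $M_v=U_v\cup\bigcup_{m\in J_v}B_m^\circ$ cover $M$. Distinct ones overlap only inside open facets, where the $\pi_v$ are unimodular affine maps. The charts $(M_v,\pi_v)$ define the affine structure.

The set $\Gamma$ is a finite union of convex polytopes

$$\{b\in P_v:\ b_m=b_{m'}=0,\ b_j=b_{v_a}\},\qquad m\ne m',\quad j\in I_a\setminus\{v_a\}.\tag{2.2}$$

These have dimension at most $n-2$. In particular $M$ is connected.

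### 2.2. Optimal transport

We use the following result [Br, Ca1, Ca2], in the form stated in [AHJMM, Theorem 1.1]. The reduction to it by symmetry follows the hypersurface case [HJMM, AH].

**Theorem 2.1 (Brenier, Caffarelli).** *Let $\Omega,\Omega^*\subset\mathbb R^n$ be bounded convex domains. Up to a constant, there is a unique convex function $u$ on $\Omega$ whose gradient carries normalized Lebesgue measure on $\Omega$ to that on $\Omega^*$. It lies in $C^\infty(\Omega)\cap C^1(\overline\Omega)$, and $\nabla u:\overline\Omega\to\overline{\Omega^*}$ is a homeomorphism. For some $c,\beta>0$,*

$$u(y')-u(y)-\langle y'-y,\nabla u(y)\rangle\ge c|y'-y|^\beta\qquad(y,y'\in\overline\Omega).$$

Let $A_v$ be the simplex of probability vectors in $\mathbb R^I$ supported on $J_v$. Choose $m\in J_v$, and apply Theorem 2.1 to the interiors of $\pi_vP_v\subset N_v$ and $A_v-e_m\subset N_v^*$. On $P_v$ define

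$$\Phi_v(b)=u(\pi_vb)+b_m,\qquad T_vb=\nabla u(\pi_vb)+e_m\in A_v,$$

normalized by $\Phi_v(v)=0$. These do not depend on $m$. For $b,b'\in P_v$,

$$\Phi_v(b')-\Phi_v(b)-\langle b'-b,T_vb\rangle\ge c|b-b'|^\beta.\tag{2.3}$$

In particular $\langle b-b',T_vb-T_vb'\rangle>0$ when $b\neq b'$.

By uniqueness, the collection $(\Phi_v,T_v)$ is equivariant under the group $W$ of permutations preserving each $I_a$. This group acts transitively on the vertices, so

$$\det D^2u=\kappa:=\frac{k_1\cdots k_r}{n!\,\mathrm{vol}(B)}.\tag{2.4}$$

**Lemma 2.2.** *Let $b\in P_v$ and $j\in I_a\setminus\{v_a\}$. Then $(T_vb)_j=0$ if and only if $b_j=b_{v_a}$.*

*Proof.* Write $p=T_vb$, and suppose $p_j=0$.

Assume first that $b_k>b_{v_a}$ for all $k\in I_a\setminus\{v_a\}$. For small $\varepsilon>0$, we then have $\pi_v(b-\varepsilon e_j)=\pi_vb'$ with $b'\in P_v$. Indeed, the inequalities for block $a$ persist by continuity. Those for the other blocks persist by (2.1), since $\max y$ does not increase. This gives

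$$0<\langle b'-b,T_vb'-p\rangle=-\varepsilon(T_vb')_j\le0,$$

a contradiction.

So $b_k=b_{v_a}$ for some $k\in I_a\setminus\{v_a\}$. If $b_j>b_k$, compare $b$ with its image under the transposition $(j\,k)$. We get $0<2(b_j-b_k)(p_j-p_k)\le0$, again a contradiction. Hence $b_j=b_{v_a}$.

Conversely, suppose $b_j=b_{v_a}$. Then $p\in\partial A_v$. If all the other inequalities defining $P_v$ are strict at $b$, the implication just proved forces $p_j=0$. In general, move $b$ towards the midpoint of the edge from $v$ that replaces $v_a$ by $j$. This segment lies in $P_v$, preserves $b_j=b_{v_a}$, and makes the other inequalities strict. Continuity of $T_v$ finishes the proof. ∎

Suppose $b\in P_v\cap P_{v'}$. The permutation $\prod_a(v_a\,v'_a)$ sends $v$ to $v'$ and fixes $b$. By Lemma 2.2 it also fixes $T_vb$. So the $\Phi_v$ and $T_v$ glue to continuous equivariant maps $\Phi:B\to\mathbb R$ and $T:B\to\bigcup_vA_v$. Put

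$$E(b,b')=\Phi(b')-\Phi(b)-\langle b'-b,Tb\rangle,\qquad Q(b,b')=\langle b-b',Tb-Tb'\rangle.$$

**Lemma 2.3.** *For all $b,b'\in B$ we have $E(b,b')\ge0$, with equality only if $b=b'$.*

*Proof.* Let $b\in P_v$. Choose $v'$ with $b'\in P_{v'}$, taking $v'_a=v_a$ whenever possible. Put $w=\prod_a(v_a\,v'_a)$. Then $wb'\in P_v$, and

$$E(b,b')=E(b,wb')+\sum_a(b'_{v_a}-b'_{v'_a})(Tb)_{v'_a}.$$

All terms are nonnegative. If they vanish, then $b=wb'$ by (2.3). If moreover $v'_a\ne v_a$ for some $a$, then $b_{v'_a}-b_{v_a}=b'_{v_a}-b'_{v'_a}>0$. Lemma 2.2 then makes the $a$-th summand positive. So $v'=v$ and $b'=b$. ∎

**Proof of part (1).** On $M_v$ put $u_v=\Phi-b_m$ with $m\in J_v$, regarded as a function of $y=\pi_vb$. On $U_v$ it is smooth and satisfies (2.4).

Now consider an open facet. By Lemma 2.3, $\Phi$ has at each point a supporting affine function that touches it only there. These functions vary continuously. So $\Phi$ is strictly convex and $C^1$ on the facet, and its gradient is a fixed linear image of $T$.

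The map $T$ sends the complement of $\bigcup_vU_v$ into $\bigcup_v\partial A_v$, which has dimension $n-1$. This complement therefore has no Monge–Ampère mass. Thus $\Phi$ is a strictly convex Alexandrov solution of $\det D^2\Phi=\kappa$ on the open facet. Such solutions are smooth [Fi, Chapter 3].

On overlaps the $u_v$ differ by affine functions, so their Hessians define the metric $g$. ∎

For $b\in B$ and $x\in\Theta$, put $\ell_b(x)=\Phi(b)+\langle x-b,Tb\rangle$, with the convention $0\cdot(-\infty)=0$. The solution is compatible with the tropical contraction in the following sense:

$$\Phi(\delta x)-\ell_b(x)\ge E(b,\delta x)\ge0,\qquad \ell_{\delta x}(x)=\Phi(\delta x).\tag{2.5}$$

The first inequality holds because $x\le\delta x$ and $Tb\ge0$ coordinatewise. For the equality, note that a coordinate raised by $\delta$ becomes minimal in its block. By Lemma 2.2, the corresponding coordinate of $T(\delta x)$ vanishes.

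## 3. The complex fibres

### 3.1. Local models

These are analytic versions of the local models in [Ya]. Let $q\in X_0$, and work in an affine chart $z_m=1$ around $q$. Put

$$I'_a=\{j\in I_a:q_j=0\}\neq\emptyset,\qquad Z=\{a:F_a(q)=0\}.$$

By $(*)$, there are holomorphic coordinates centred at $q$, on a polydisc of radius $\rho<1$, in which $X_t$ is given by

$$\prod_{j\in I'_a}\tilde z_j=t^{\lambda_a}w_a\quad(a\in Z),\qquad \prod_{j\in I'_a}\tilde z_j=t^{\lambda_a}\quad(a\notin Z).\tag{3.1}$$

Here the $\tilde z_j$ and $w_a$ are among the coordinates, and are unit multiples of $z_j$ and $F_a$. Finitely many such polydiscs cover $X_t$ for small $t$. Thus $X_t$ is smooth for small $t\ne0$. Being a complete intersection, it is connected.

Let $\Omega_t$ be the residue volume form. The measure $\mu_t$ is proportional to $|\Omega_t|^2$. We normalize such measures by $|d\log z|^2=d\log|z|\,d\arg z$.

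### 3.2. One torus chart for each vertex

Let $O\Subset S_v$ be open. Define $X_t(v,O)$ to be the set of $z\in X_t$ such that $z_j\ne0$ for $j\in J_v$, the maximum of the $|z_j|$ is attained on $J_v$, and $\pi_vx(z)\in\pi_vO$. Define $f_{v,t}:X_t(v,O)\to O$ by $\pi_vf_{v,t}=\pi_vx$.

**Lemma 3.1.** *For small $t$ and $m\in J_v$, the functions $\zeta_j=L^{-1}\log(z_j/z_m)$, $j\in J_v\setminus\{m\}$, give a biholomorphism*

$$X_t(v,O)\cong\{\zeta=y+i\theta:\ y\in\pi_vO\}\big/\tfrac{2\pi i}{L}\mathbb Z^n.$$

*In this chart $\Omega_t=\pm h_t\bigwedge_jd\log(z_j/z_m)$, with $h_t=1+O(e^{-cL})$.*

*Proof.* Fix $(z_j)_{j\in J_v}$ with largest modulus one, lying over $b\in O$. The equations for the remaining coordinates are

$$z_{v_a}=\varepsilon_aF_a(z),\qquad \varepsilon_a=t^{\lambda_a}\Big/\prod_{j\in I_a\setminus\{v_a\}}z_j.$$

Here $|\varepsilon_a|=e^{Lb_{v_a}}\le e^{-cL}$. By the contraction mapping theorem there is a unique solution in the closed unit polydisc. It is exponentially small and depends holomorphically on the data. The residue formula gives $h_t=\det(\mathrm{Id}-(\varepsilon_a\,\partial F_a/\partial z_{v_{a'}})_{a,a'})^{-1}$. ∎

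With $\max_j|z_j|=1$, put $\sigma_a(z)=-L^{-1}\log|F_a(z)|\ge0$. Where no $z_j$ vanishes, both $\delta_t-x$ and $f_{v,t}-x$ have nonnegative entries whose sum over $I_a$ is $\sigma_a$.

**Lemma 3.2.** *Let $K\subset O\Subset M_v$, with $K$ compact and $O$ open. For small $t$, we have $\delta_t^{-1}(K)\subset X_t(v,O)$, and $|\delta_t-f_{v,t}|\le C/L$ on $X_t(v,O)$. Over $U_v$ the two maps agree.*

*Proof.* It suffices to work separately over $U_v$ and over the open facets.

If $\delta_tz\in U_v$, then $\delta$ can have raised only the coordinates $v_a$. So $x(z)$ and $\delta_tz$ agree on $J_v$. Conversely, if $f_{v,t}z=b\in U_v$, the choice $c_a=b_{v_a}$ shows that $\delta_tz=b$.

Now suppose that $\delta_tz$ or $f_{v,t}z$ lies in a fixed compact subset of $B_m^\circ$. Then $x_j(z)\le-c$ for $j\ne m$. So $z$ is exponentially close to a coordinate point, where no $F_a$ vanishes. Hence $\sigma_a=O(1/L)$, and both claims follow. ∎

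**Lemma 3.3.** *We have $(\delta_t)_*\mu_t\to\mu$. There are constants $c_t\to1$ such that, in the charts of Lemma 3.1,*

$$\mu_t=c_t|h_t|^2\,\frac{dy}{\mathrm{vol}(B)}\Big(\frac L{2\pi}\Big)^nd\theta.\tag{3.2}$$

*Proof.* Put $\nu_t=(2\pi L)^{-n}|\Omega_t|^2$. In each model (3.1), $\Omega_t$ is uniformly comparable to the residue form of the model equations.

On $\{\tilde z_1\cdots\tilde z_k=\tau,\ |\tilde z_j|<1\}$ the residue form is $\pm d\log\tilde z_2\wedge\dots\wedge d\log\tilde z_k$. Its mass is at most $C(1+|\log|\tau||)^{k-1}$. Powers of $\log|w_a|$ are locally integrable. So the $|\Omega_t|^2$-mass of a model is $O(L^{e})$, where $e=\sum_a(|I'_a|-1)$. Unless $q$ is a coordinate point, $e\le n-1$, and the $\nu_t$-mass tends to zero.

At the $m$-th coordinate point we have $Z=\emptyset$. The numbers $L^{-1}\log|\tilde z_j|$ define a point of $B_m$ within $C/L$ of $\delta_tz$. Under this map $\nu_t$ pushes forward to at most $C\,\mathrm{vol}$. Hence, for every closed $K\subset B$,

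$$\limsup_{t\to0}\nu_t(\delta_t^{-1}K)\le C\,\mathrm{vol}(K).$$

Over compact subsets of $\bigcup_vU_v$, Lemmas 3.1 and 3.2 give $(\delta_t)_*\nu_t=(1+o(1))\mathrm{vol}$. This open set has full measure, so $(\delta_t)_*\nu_t\to\mathrm{vol}$ on $B$. Dividing by the total mass proves the lemma. ∎

## 4. Convergence of the potentials

Write $dd^c=2i\partial\bar\partial$. Call a function $\varphi$ on $X_t$ a *potential* if $\varphi-x_m$ is plurisubharmonic on $\{z_m\ne0\}$ for every $m$. The currents $dd^c(\varphi-x_m)$ then glue to a current $\omega_\varphi\in[\omega_t]$. For bounded $\varphi$, let $\mathrm{MA}(\varphi)$ be $\omega_\varphi^n$ divided by its total mass $(2\pi/L)^nk_1\cdots k_r$. The rescaled Fubini–Study form $\omega_{FS,t}$ has a potential of size $O(1/L)$.

Each $\ell_b\circ x$ is a potential, because $Tb$ is a probability vector. By (2.5), the continuous function

$$\Phi_t:=\Phi\circ\delta_t=\max_{b\in B}\ell_b\circ x$$

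is therefore a potential too. Let $\varphi_t$ be the potential of $\omega_t$, normalized by $\int(\varphi_t-\Phi_t)\,d\mu_t=0$.

We use two estimates of Li [Li2, Theorems 1.3 and 1.4], valid for every polarized algebraic Calabi–Yau degeneration. There are $\alpha,C>0$ such that, for small $t$,

$$\operatorname{osc}\varphi_t\le C,\qquad \int e^{-\alpha(\psi-\sup\psi)}d\mu_t\le C\quad\text{for all }\psi\in\mathrm{PSH}(X_t,\omega_{FS,t}).\tag{4.1}$$

The next lemma is Kołodziej's argument, as in [GZ, EGZ]. We include it to show that the constants are uniform.

**Lemma 4.1.** *Put $m_t(s)=\mu_t\{\varphi_t<\Phi_t-s\}$. If $m_t(s)\le c$, then $\varphi_t\ge\Phi_t-s-Cm_t(s)^{1/(2n)}$ on $X_t$.*

*Proof.* Let $\mathrm{Cap}(K)$ be the supremum of the normalized Monge–Ampère masses on $K$ of $\omega_{FS,t}$-psh functions $\psi$ with $-1\le\psi\le0$.

Let $K$ be compact and nonpluripolar, with extremal function $V_K^*$, and put $R=\max(1,\sup V_K^*)$. Testing with $V_K^*/R-1$ gives $\mathrm{Cap}(K)\ge R^{-n}$. Applying (4.1) to $V_K^*$ gives $\mu_t(K)\le Ce^{-\alpha R}$. Hence $\mu_t\le C_1\mathrm{Cap}^2$.

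Subtract the Fubini–Study potential and a common constant from $\varphi_t$ and $\Phi_t$, so that $-C_0\le\Phi_t\le0$. For $\psi$ as above and $0<\tau\le1$, the function

$$(1-\tau)\Phi_t+\tau\psi-s-\tau C_0$$

lies between $\Phi_t-s-\tau(1+C_0)$ and $\Phi_t-s$. The comparison principle, applied to this function and $\varphi_t$, gives

$$\tau^n\,\mathrm{Cap}\{\varphi_t<\Phi_t-s-\tau(1+C_0)\}\le m_t(s).$$

So $m_t(s+\tau(1+C_0))\le C_1\tau^{-2n}m_t(s)^2$. The choice $\tau=(2C_1m_t(s))^{1/(2n)}$ at least halves $m_t$. Iterating and summing the increments proves the lemma. ∎

**Proposition 4.2.** *We have $\sup_{X_t}|\varphi_t-\Phi_t|\to0$.*

*Proof.* It suffices to prove this along a subsequence of any given sequence $t\to0$.

*Step 1: convergence in mean.* Over $U_v$ we have $\Phi_t-x_m=u_v(y)$ in the charts of Lemma 3.1. By (2.4) and (3.2), $\mathrm{MA}(\Phi_t)=(1+o(1))\mu_t$ over compact subsets of $\bigcup_vU_v$. Both are probability measures, and these subsets carry almost all the mass. So their difference tends to zero in total variation.

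Put $f=\varphi_t-\Phi_t$, which is uniformly bounded by (4.1). Integration by parts gives

$$\frac{1}{\int\omega_t^n}\sum_{k=0}^{n-1}\int 2i\partial f\wedge\bar\partial f\wedge\omega_t^k\wedge\omega_{\Phi_t}^{n-1-k}=\int f\,(\mathrm{MA}(\Phi_t)-\mu_t)\longrightarrow0.$$

Keep the term $k=0$ and use periodicity in $\theta$. We find that $\nabla_\zeta f\to0$ in $L^2_{loc}$ on the tube $\pi_vU_v+i\mathbb R^n$.

On the larger tube $\pi_vS_v+i\mathbb R^n$, the functions $\varphi_t-x_m$ are defined on any compact set for small $t$. They are plurisubharmonic and uniformly bounded. Pass to a subsequence that converges in $L^1_{loc}$ for every $v$. Since the periods tend to zero, each limit is independent of $\theta$, and so is a convex function of $y$. Write it as $\Phi-b_m+\chi_v$, with $\chi_v$ continuous on $S_v$. The gradient estimate shows that $\chi_v$ is constant on $U_v$.

For compact $K\subset M_v$, Lemmas 3.2 and 3.3 give

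$$\int_{\delta_t^{-1}K}|f-\chi_v\circ\delta_t|\,d\mu_t\to0.$$

Hence the $\chi_v$ agree on overlaps of the $M_v$. They define a continuous function on the connected space $M$ that takes finitely many values on a dense set. This function is constant, and the normalization of $\varphi_t$ makes it zero. Thus $\int|f|\,d\mu_t\to0$, and $\chi_v=0$ on all of $S_v$ by continuity.

*Step 2: one-sided bounds.* Lemma 4.1 now gives $\varphi_t\ge\Phi_t-o(1)$ on $X_t$. Hartogs' lemma gives

$$\varphi_t\le\Phi\circ f_{v,t}+o(1)\quad\text{on }X_t(v,O),\ \text{for every }O\Subset S_v.\tag{4.2}$$

Note that $O$ may meet $\Gamma$.

*Step 3: the global upper bound.* Take any points $z_t\in X_t$. After passing to a subsequence, $z_t\to q\in X_0$ and $x(z_t)\to x\in\Theta$. Put $b=\delta(x)$. We must show that $\limsup\varphi_t(z_t)\le\Phi(b)$.

Use the model (3.1) at $q$. For $a\in Z$, choose $R_a>0$ such that

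$$\prod_{j\in I'_a}\max\big(|\tilde z_j(z_t)|,R_a\big)=|t|^{\lambda_a}\rho/2.$$

This is possible because $w_a(z_t)\to0$. We also have $R_a\to0$.

For $a\in Z$ and $j\in I'_a$, let $\tilde z_j$ range over the closed disc of radius $\max(|\tilde z_j(z_t)|,R_a)$. Determine $w_a$ from (3.1), and keep all other coordinates fixed. This defines an analytic polydisc in $X_t$ containing $z_t$.

On this polydisc $\varphi_t-x_m$ is plurisubharmonic and $x_m=O(1/L)$. By the maximum principle, some point $z'_t$ of its distinguished boundary satisfies

$$\varphi_t(z_t)\le\varphi_t(z'_t)+O(1/L).$$

At $z_t'$ all $|F_a|$ are bounded below, so the sum of $x(z'_t)$ over $I_a$ tends to $-\lambda_a$.

Pass to a subsequence with $L^{-1}\log R_a\to c_a\in[-\infty,0]$, and put $c_a=-\infty$ for $a\notin Z$. Then $x_j(z'_t)\to\max(x_j,c_a)$ for $j\in I_a$. By the definition of $\delta$, this says that $x(z'_t)\to b$. Choose $v$ with $b\in P_v\subset S_v$. Then (4.2) gives $\limsup\varphi_t(z'_t)\le\Phi(b)$. ∎

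The following proposition proves part (5).

**Proposition 4.3.** *On the tube over $M_v$, we have $\varphi_t-x_m\to u_v(y)$ in $C^\infty_{loc}$. For each open $V\Subset M$ and small $t$, there are an open set $Y_t\subset X_t$ and a smooth torus bundle $f_t:Y_t\to V$ with these properties.*

- *We have $\sup|f_t-\delta_t|\to0$. For compact $K\subset V$, the set $Y_t$ contains $\delta_t^{-1}K$ when $t$ is small.*
- *The fibres have diameter $O(1/L)$. On vectors orthogonal to the fibres, $df_t$ multiplies lengths by $1+o(1)$.*
- *We have $(f_t)_*\mu_t=(1+o(1))\mu$, uniformly on $V$.*

*Proof.* Uniform convergence on compact sets follows from Proposition 4.2 and Lemma 3.2. By (2.4) and (3.2),

$$(dd^c(\varphi_t-x_m))^n=c_t|h_t|^2(dd^cu_v)^n.$$

On a small ball, replace $\zeta_1$ by a suitable primitive of $\sqrt{c_t}\,h_t$ in the $\zeta_1$ direction. The new coordinates converge smoothly to the old ones. In them, $\varphi_t-x_m$ solves exactly the same constant-determinant equation as $u_v$.

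Savin's small perturbation theorem [Sa, Theorem 1.1], together with Schauder estimates, says that solutions of this equation which converge uniformly to a smooth strictly plurisubharmonic solution converge in $C^\infty_{loc}$. This proves the first claim.

Choose $V\Subset V'\Subset M$, and nonnegative functions $\rho_v\in C_c^\infty(M_v)$ whose sum is one near $\overline{V'}$. On $\delta_t^{-1}V'$ put

$$f_t=\frac{\sum_v\rho_v(f_{v,t})\,f_{v,t}}{\sum_v\rho_v(f_{v,t})}.$$

Wherever two terms occur, they lie in a fixed compact subset of one open facet. So this average lies in $M$.

On such a subset, $f_{v,t}-f_{v',t}$ is a linear combination of the $\sigma_a$ with constant vector coefficients. The $\sigma_a$ are pluriharmonic there and of size $O(1/L)$, so they tend to zero smoothly in the $\zeta$ coordinates. Hence $\pi_vf_t-y\to0$ in $C^\infty_{loc}$ over $V'\cap M_v$.

By the inverse function theorem, the fibres over $V$ are graphs over the $\theta$-torus. Put $Y_t=f_t^{-1}V$. The three properties follow from Lemma 3.2, the first claim, and (3.2). ∎

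## 5. Almost all geodesics avoid the discriminant

Let $d$ be the Riemannian distance on $(M,g)$. For $b,b'\in U_v$, consider the segment $y+\tau\xi$, $0\le\tau\le1$, from $\pi_vb$ to $\pi_vb'$. By Cauchy–Schwarz, its squared length is at most $\int_0^1D^2u_v(\xi,\xi)\,d\tau=Q(b,b')$. By continuity,

$$d(b,b')^2\le Q(b,b')\le C|b-b'|\qquad(b,b'\in P_v\cap M).\tag{5.1}$$

Since $M$ is connected, it has finite diameter $D_0$.

**Lemma 5.1.** *If $\delta_tz_t\to b\in M$ and $\delta_tz_t'\to b'\in M$, then $\limsup d_t(z_t,z_t')\le d(b,b')$. Moreover, $\operatorname{diam}X_t\le D$ for a constant $D$.*

*Proof.* Take a curve in $M$ from $b$ to $b'$, and apply Proposition 4.3 to a neighbourhood of it. Adjust its endpoints to $f_tz_t$ and $f_tz'_t$, lift it horizontally from $z_t$, and finish inside a fibre. This proves the first claim.

Choose $V\Subset M$ with $\mu(V)>2/3$. For small $t$, the set $\delta_t^{-1}V$ has measure at least $2/3$ and diameter at most $D_0+1$. If a point is at distance $R$ from this set, the Bishop–Gromov inequality gives $(R/(R+D_0+2))^{2n}\le1/2$. So $R$ is bounded. ∎

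**Lemma 5.2.** *For every compact $K\subset M$ and $\varepsilon>0$, there is $\eta\in C_c^\infty(M)$ with $\eta=1$ on $K$ and $\int|\nabla\eta|_g\,d\mu<\varepsilon$.*

*Proof.* On $U_v$ put $G=\operatorname{tr}\big((D^2u_v)^{-1}\big)$. Changing variables to $p=\nabla u_v(y)$ gives

$$\int_{U_v}G\,dy=\kappa^{-1}\sum_i\int\frac{\partial y_i}{\partial p_i}\,dp.$$

The domain of $p$ is bounded and convex, and $y_i$ is bounded and increasing in $p_i$. So $G$ is integrable.

Let $\Gamma_s$ be the Euclidean $s$-neighbourhood of $\Gamma$ in $B$. Then $\mathrm{vol}(\Gamma_s)\le Cs^2$. Take an $s^{-1}$-Lipschitz function $\eta_s$ that vanishes on $\Gamma_s$ and equals one outside $\Gamma_{2s}$. By Cauchy–Schwarz,

$$\int|\nabla\eta_s|_g\,d\mu\le\frac Cs\int_{\Gamma_{2s}}G^{1/2}\,d\mu\le C\Big(\int_{\Gamma_{2s}}G\,d\mu\Big)^{1/2}\longrightarrow0\qquad(s\to0).$$

Now smooth $\eta_s$ on $M$. ∎

We use the Cheeger–Colding segment inequality [CC, Theorem 2.11]. On a closed $2n$-manifold with $\mathrm{Ric}\ge0$, diameter at most $D$ and normalized volume $\mu_t$, it states that for continuous $h\ge0$,

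$$\iint\Big(\inf_\gamma\int_\gamma h\Big)\,d\mu_t(z)\,d\mu_t(z')\le C(n)\,D\int h\,d\mu_t.\tag{5.2}$$

The infimum is over minimizing geodesics from $z$ to $z'$.

**Proposition 5.3.** *(a) Almost every pair of points of $M$ is joined by a minimizing geodesic in $M$.*

*(b) If $\delta_tz_t\to b\in M$ and $\delta_tz_t'\to b'\in M$, then $d_t(z_t,z_t')\to d(b,b')$.*

*Proof.* Fix a sequence $t\to0$, a compact set $K\subset M$ and $\varepsilon>0$. Take $\eta$ from Lemma 5.2, with support $S$, and take $f_t$ over a neighbourhood of $S$. Since $f_t$ is proper, $\eta\circ f_t$ extends by zero to a smooth function $\eta_t$ on $X_t$. For small $t$ we have $\int|\nabla\eta_t|\,d\mu_t\le2\varepsilon$.

Call a pair of points of $f_t^{-1}K$ *good* if some minimizing geodesic between them stays in $f_t^{-1}S$. For any other pair, every minimizing geodesic has $\int_\gamma|\nabla\eta_t|\ge1$. By (5.2), the pairs that are not good have measure at most $C\varepsilon$. Here $C$ is independent of $K$ and $\varepsilon$.

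Let $\mathcal G\subset K\times K$ be the closed set of subsequential limits of images of good pairs. Above any compact subset of $(K\times K)\setminus\mathcal G$, there are eventually no good pairs. Therefore

$$(\mu\otimes\mu)\big((K\times K)\setminus\mathcal G\big)\le C\varepsilon.\tag{5.3}$$

Let $(q,q')\in\mathcal G$ be the limit of the images of good pairs $(w_t,w'_t)$. Their geodesics project to curves in $S$. By Lemma 5.1, these curves have length at most

$$(1+o(1))\,d_t(w_t,w_t')\le d(q,q')+o(1).$$

By Arzelà–Ascoli, a subsequence converges to a minimizing geodesic in $S$ from $q$ to $q'$. It also follows that $d_t(w_t,w'_t)\to d(q,q')$. Letting $\varepsilon\to0$ and exhausting $M$ proves (a).

For (b), pass to a subsequence along which $d_t(z_t,z'_t)$ has a limit $l$. Let $K$ be the union of small closed balls of radius $\rho$ around $b$ and $b'$. For small $\varepsilon$, (5.3) shows that $\mathcal G$ contains a pair $(q,q')$ in the product of these balls. The triangle inequality and Lemma 5.1 give

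$$d(b,b')\le d(q,q')+2\rho\le l+4\rho.$$

Let $\rho\to0$. The reverse inequality is Lemma 5.1. ∎

**Corollary 5.4.** *For all $b\in M$ and $s>0$,*

$$\int_Me^{-s\,d(b,q)^2}\,d\mathrm{vol}(q)\le\kappa^{-1/2}(\pi/s)^{n/2}.$$

*Proof.* Since $\det D^2u$ is constant, Calabi's formula [Cal] gives

$$\mathrm{Ric}(g)_{ij}=\tfrac14u^{kl}u^{pq}u_{ikp}u_{jlq},$$

which is positive semidefinite. The Riemannian measure of $g$ is $\sqrt\kappa\,\mathrm{vol}$.

Let $\mathcal D_b\subset T_bM$ be the set of $\xi$ for which $\exp_b(\tau\xi)$, $0\le\tau\le1$, is defined and minimizing. On $\mathcal D_b$ the Jacobian of $\exp_b$ is at most one. This is Bishop's inequality along a single geodesic, and it does not require completeness.

For almost every $b$, the set $\exp_b(\mathcal D_b)$ has full measure by Proposition 5.3(a). The area formula then bounds the Riemannian integral by $\int_{\mathbb R^n}e^{-s|\xi|^2}d\xi$. Continuity extends the bound to every $b\in M$. ∎

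## 6. The completion is a sphere

The next lemma is a Gaussian version of the monotonicity formula of Collins and Tong [CT]. We give a direct proof.

**Lemma 6.1.** *There is $c_0>0$ such that, for all $v$, all $b\in P_v$ and all $s\ge1$,*

$$\mathcal F(s):=\int_{U_v}e^{-sQ(b,q)}\,d\mathrm{vol}(q)\ge c_0s^{-n/2}.$$

*Proof.* Work in the chart $\pi_v$, and put $y_0=\pi_vb$. Write

$$\xi=y-y_0,\qquad \xi^*=\nabla u_v(y)-\nabla u_v(y_0),\qquad H=D^2u_v(y).$$

Then $Q=\langle\xi,\xi^*\rangle$, and its derivative along the radial vector field $\xi$ is $Q+H(\xi,\xi)$.

The domain is convex, so we may integrate by parts in polar coordinates centred at $y_0$. Dropping the boundary term, which has a favourable sign, gives

$$s\int\big(Q+H(\xi,\xi)\big)e^{-sQ}dy\le n\mathcal F(s).$$

The gradient image is also convex, and $dp=\kappa\,dy$ for $p=\nabla u_v$. The same argument in the variable $p$ gives

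$$s\int\big(Q+H^{-1}(\xi^*,\xi^*)\big)e^{-sQ}dy\le n\mathcal F(s).$$

Add these inequalities and use $H(\xi,\xi)+H^{-1}(\xi^*,\xi^*)\ge2Q$. The result is $-4s\mathcal F'(s)\le2n\mathcal F(s)$. So $s^{n/2}\mathcal F(s)$ is nondecreasing. Finally, $\mathcal F(1)\ge c_0$ because $Q$ is bounded. ∎

**Proof of part (2).** We first prove both inequalities for distinct $b,b'\in M$.

*Lower bound.* Fix an integer $N\ge2e\,\kappa^{-1/2}(2\pi)^{n/2}/c_0$. Suppose that a curve in $M$ of length $l\le1$ joins $b$ to $b'$. Put

$$s=l^{-2},\qquad \rho=\frac{|b-b'|}{2N}.$$

Choose points $b^1,\dots,b^N$ on the curve with $|b^i-b|=2i\rho$. The open Euclidean balls of radius $\rho$ around them are disjoint.

For each $i$, choose a vertex $v^i$ with $b^i\in P_{v^i}$. For $q\in U_{v^i}$, inequalities (5.1) and (2.3) give

$$\tfrac s2\,d(b,q)^2\le1+sQ(b^i,q),\qquad Q(b^i,q)\ge c|b^i-q|^\beta.$$

Apply Corollary 5.4 with parameter $s/2$. Restrict the integral to the parts of the $U_{v^i}$ inside the $N$ disjoint balls, and use Lemma 6.1. We get

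$$\kappa^{-1/2}(2\pi/s)^{n/2}\ge\frac Ne\Big(c_0s^{-n/2}-\mathrm{vol}(B)\,e^{-cs\rho^\beta}\Big).$$

By the choice of $N$, this forces $\mathrm{vol}(B)\,e^{-cs\rho^\beta}\ge\frac12c_0s^{-n/2}$. Hence

$$|b-b'|^\beta\le Cl^2\big(1+\log(1/l)\big)\le C'l.$$

For $l>1$, the inequality $|b-b'|^\beta\le C'l$ holds because $B$ is bounded. Taking the infimum over curves proves the lower bound.

*Upper bound.* By continuity and finiteness of the diameter, we may assume that $b,b'$ are close and generic. Project the segment $[b,b']$ radially onto $B$ from the barycentre of the product of simplices. The resulting path has Euclidean length at most $C|b-b'|$. It avoids $\Gamma$, because the cone over $\Gamma$ has codimension at least two.

The path meets each convex set $P_v\cap B_m$ in an interval. So it splits into a bounded number of arcs, each with both endpoints in one set $P_v\cap M$. Applying (5.1) to each arc gives $d(b,b')\le C|b-b'|^{1/2}$.

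The two bounds show that $d$ and the Euclidean distance are uniformly equivalent on $M$. Their completions are therefore both $B$, and the bounds extend to $B$. ∎

**Proof of part (3).** By continuity, $d^2\le Q$ holds on all of $P_v\times P_v$. Let $P$ be one of the polytopes (2.2). Let $\Pi$ be the orthogonal projection of $\mathbb R^I$ onto the direction space of $P$. Following Minty [Mi], put $\Psi(b)=\Pi(b+Tb)$. For $b,b'\in P$,

$$d(b,b')^2\le\langle b-b',\Pi(Tb-Tb')\rangle\le\tfrac14|\Psi(b)-\Psi(b')|^2.$$

So $(P,d)$ is a Lipschitz image of the bounded set $\Psi(P)$, which lies in a Euclidean space of dimension at most $n-2$. Its $(n-2)$-dimensional Hausdorff measure is finite. Finitely many such $P$ cover $\Gamma$. ∎

## 7. The contraction is a Gromov–Hausdorff approximation

It remains to control the points of $X_t$ whose images approach $\Gamma$.

**Lemma 7.1.** *Suppose that $\delta_tz_t\to b\in B$ along a sequence $t\to0$, and let $0<\rho<D$. Along a subsequence there are points $w_t\in X_t$ such that*

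$$d_t(z_t,w_t)\le\rho,\qquad \delta_tw_t\to q\in M,\qquad E(b,q)\le C\rho^2.$$

*The constant $C$ depends only on $n$.*

*Proof.* Put $b_t=\delta_tz_t$ and $\varepsilon_t=\sup|\varphi_t-\Phi_t|$. By Proposition 4.2, $\varepsilon_t\to0$. Define

$$H_t=\varphi_t-\ell_{b_t}\circ x+\varepsilon_t.$$

By (2.5),

$$H_t(w)\ge E(b_t,\delta_tw)\ge0,\qquad H_t(z_t)\le2\varepsilon_t.$$

The function $H_t$ is integrable, and is smooth near $z_t$. Since $\ell_{b_t}\circ x$ is a potential, $dd^cH_t\le\omega_t$. Taking traces gives $\Delta_{g_t}H_t\le n$ in the sense of distributions. The heat semigroup therefore satisfies

$$(e^{\rho^2\Delta}H_t)(z_t)\le2\varepsilon_t+n\rho^2.$$

Let $\mathcal B_t$ be the $d_t$-ball of radius $\rho$ around $z_t$. Since $\mathrm{Ric}(g_t)=0$, the Li–Yau estimate [LY] bounds the heat kernel at time $\rho^2$ below by $c(n)/\mathrm{Vol}(\mathcal B_t)$ on $\mathcal B_t$. So for small $t$, we have $H_t\le C\rho^2$ on at least half of $\mathcal B_t$.

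By Bishop–Gromov, $\mu_t(\mathcal B_t)\ge(\rho/D)^{2n}$. Choose an open set $V\Subset M$ with $\mu(V)>1-\frac12(\rho/D)^{2n}$. By Lemma 3.3, for small $t$ there is a point $w_t\in\mathcal B_t\cap\delta_t^{-1}V$ with $H_t(w_t)\le C\rho^2$. Pass to a subsequence along which $\delta_tw_t$ converges in $\overline V$. ∎

**Proof of part (4).** Weak convergence of the measures is Lemma 3.3. Since $\mu$ has full support, the images of $\delta_t$ become dense in $B$.

By compactness of $B$, it remains to prove the following. If $\delta_tz_t\to b$ and $\delta_tz'_t\to b'$ in $B$, and $d_t(z_t,z'_t)\to l$, then $l=d(b,b')$.

Apply Lemma 7.1 to both sequences, obtaining points $q,q'\in M$. Proposition 5.3(b) and the triangle inequality give

$$|l-d(q,q')|\le2\rho.$$

The function $E$ is continuous on $B\times B$, and by Lemma 2.3 it vanishes only on the diagonal. So $q\to b$ and $q'\to b'$ as $\rho\to0$. By part (2), $d(q,q')\to d(b,b')$. Hence $l=d(b,b')$, which completes the proof of the Theorem. ∎

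## References

[AH] R. Andreasson, J. Hultgren, *Solvability of Monge–Ampère equations and tropical affine structures on reflexive polytopes*, preprint, 2023.

[AHJMM] R. Andreasson, J. Hultgren, M. Jonsson, E. Mazzon, N. McCleerey, *Regularity of the solution to a real Monge–Ampère equation on the boundary of a simplex*, arXiv:2403.01620.

[BL] H. Blum, Y. Liu, *Valuative independence for Calabi–Yau varieties*, arXiv:2604.27890.

[Br] Y. Brenier, *Polar factorization and monotone rearrangement of vector-valued functions*, Comm. Pure Appl. Math. 44 (1991).

[Ca1] L. Caffarelli, *The regularity of mappings with a convex potential*, J. Amer. Math. Soc. 5 (1992).

[Ca2] L. Caffarelli, *Boundary regularity of maps with convex potentials*, Comm. Pure Appl. Math. 45 (1992).

[Cal] E. Calabi, *Improper affine hyperspheres of convex type and a generalization of a theorem by K. Jörgens*, Michigan Math. J. 5 (1958).

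[CC] J. Cheeger, T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).

[CT] T. Collins, F. Tong, *Boundary regularity of optimal transport maps on convex domains*, preprint, 2025.

[EGZ] P. Eyssidieux, V. Guedj, A. Zeriahi, *Singular Kähler–Einstein metrics*, J. Amer. Math. Soc. 22 (2009).

[Fi] A. Figalli, *The Monge–Ampère Equation and Its Applications*, EMS, 2017.

[GO] K. Goto, Y. Odaka, *Special Lagrangian fibrations, Berkovich retraction, and crystallographic groups*, Int. Math. Res. Not. (2024).

[Gr] M. Gross, *Toric degenerations and Batyrev–Borisov duality*, Math. Ann. 333 (2005).

[GTZ] M. Gross, V. Tosatti, Y. Zhang, *Gromov–Hausdorff collapsing of Calabi–Yau manifolds*, arXiv:1304.1820.

[GW] M. Gross, P. M. H. Wilson, *Large complex structure limits of K3 surfaces*, J. Differential Geom. 55 (2000).

[GY] K. Goto, Y. Yamamoto, *Toric degenerations of Calabi–Yau complete intersections and metric SYZ conjecture*, arXiv:2407.09133.

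[GZ] V. Guedj, A. Zeriahi, *Intrinsic capacities on compact Kähler manifolds*, J. Geom. Anal. 15 (2005).

[HJMM] J. Hultgren, M. Jonsson, E. Mazzon, N. McCleerey, *Tropical and non-Archimedean Monge–Ampère equations for a class of Calabi–Yau hypersurfaces*, arXiv:2208.13697.

[KS1] M. Kontsevich, Y. Soibelman, *Homological mirror symmetry and torus fibrations*, in *Symplectic Geometry and Mirror Symmetry*, World Scientific, 2001.

[KS2] M. Kontsevich, Y. Soibelman, *Affine structures and non-archimedean analytic spaces*, arXiv:math/0406564.

[Li1] Y. Li, *Strominger–Yau–Zaslow conjecture for Calabi–Yau hypersurfaces in the Fermat family*, Acta Math. 229 (2022); arXiv:1912.02360.

[Li2] Y. Li, *Uniform Skoda integrability and Calabi–Yau degeneration*, Anal. PDE 17 (2024); arXiv:2006.16961.

[Li3] Y. Li, *Valuative independence and metric SYZ conjecture*, arXiv:2605.00516.

[LY] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).

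[Mi] G. Minty, *Monotone (nonlinear) operators in Hilbert space*, Duke Math. J. 29 (1962).

[Od] Y. Odaka, *Tropical geometric compactification of moduli, II*, Int. Math. Res. Not. (2019).

[OO] Y. Odaka, Y. Oshima, *Collapsing K3 Surfaces, Tropical Geometry and Moduli Compactifications of Satake, Morgan–Shalen Type*, MSJ Memoirs 40, 2021.

[PS] L. Pille-Schneider, *Hybrid toric varieties and the non-archimedean SYZ fibration on Calabi–Yau hypersurfaces*, arXiv:2210.05578.

[Sa] O. Savin, *Small perturbation solutions for elliptic equations*, Comm. Partial Differential Equations 32 (2007).

[TZ] V. Tosatti, Y. Zhang, *Collapsing hyperkähler manifolds*, Ann. Sci. Éc. Norm. Supér. 53 (2020).

[Ya] Y. Yamamoto, *Non-archimedean SYZ fibrations via tropical contractions*, arXiv preprint, April 2024.
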